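# The topological type of the space of marked groups

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the homeomorphism type of the space $\mathcal G_m$ of marked groups on $m\geq 2$ generators. We prove that every effectively closed subset of the Cantor space is computably homeomorphic to a clopen subset of $\mathcal G_m$. We deduce that $\mathcal G_m$ is homeomorphic to an explicit space that does not depend on $m$, and that its Cantor–Bendixson rank is the Church–Kleene ordinal $\omega_1^{\mathrm{CK}}$. This answers a question of Grigorchuk. We also obtain a finitely presented group with decidable word problem that is not a limit of isolated groups, and a property of marked groups that is decidable from word problem algorithms but is not clopen.

## 1. Introduction

What does the space of all finitely generated groups look like? Let $F_m$ be the free group of rank $m$. A **marked group** on $m$ generators is a quotient $F_m/N$, which we identify with the normal subgroup $N$. These form a compact subspace $\mathcal G_m$ of $\{0,1\}^{F_m}$, introduced by Grigorchuk [Gri84]. The space $\mathcal G_1$ is a convergent sequence. For $m\geq2$ the space is uncountable, but it is not a Cantor set, because it has isolated points. The following problem goes back to Grigorchuk [Gri05]; see also [Cor11].

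**Problem 1.1.** Determine the topological type of $\mathcal G_m$ for $m\geq 2$. In particular, what is its Cantor–Bendixson rank?

### State of the art

Cornulier, Guyot and Pitsch [CGP07] characterized the isolated points of $\mathcal G_m$. They observed that isolated groups have decidable word problem, so a group of Miller [Mil81] shows that isolated points are not dense. Criteria for a group to lie in the perfect kernel were given in [BCGS14]. Cornulier [Cor11] constructed 2-generated virtually metabelian groups of Cantor–Bendixson rank $\omega^n$ for every $n$. Thus the rank of $\mathcal G_m$ is at least $\omega^\omega$. We know of no better lower bound, nor of an earlier proof that $\mathcal G_2$ and $\mathcal G_3$ are homeomorphic. Rauzy [Rau21] studied $\mathcal G_m$ with the tools of computable analysis.

Our starting point is Carrasco-Vargas's treatment of the space of subshifts [CV25, Chapter 6]; see also [CV26]. He regards this space as an effectively closed set, in which the subsystems of a subshift of finite type form a clopen set. By effective compactness, the algorithmic properties of that one subshift then constrain the topology of the ambient space. He uses this to rule out isolated points near subshifts of finite type with nonzero Medvedev degree.

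We apply this idea with finitely presented groups in the role of subshifts of finite type. To prescribe the topology completely, we need a simulation theorem that controls *all* the nearby quotients of the simulating group. Higman's embedding theorem [Hig61] does not give this control.

### Main results

**Theorem 1.2.** *Let $P\subset\{0,1\}^{\mathbb N}$ be a nonempty effectively closed set. There are a 2-generated finitely presented group $\Delta$ and elements $c_1,c_2\in\Delta$ such that*
$$\{N\trianglelefteq\Delta \ :\ c_1\notin N,\ c_2\notin N\}$$
*is computably homeomorphic to $P$. The trivial subgroup corresponds to the lexicographically least element of $P$.*

Let $(P_e)_{e\in\mathbb N}$ be the standard numbering of the effectively closed subsets of $\{0,1\}^{\mathbb N}$, and let
$$\mathcal U=\{0^\infty\}\cup\bigcup_{e\in\mathbb N}0^e1P_e .$$
Topologically, $\mathcal U$ is the one-point compactification of the disjoint union of all effectively closed sets. The next two results solve Problem 1.1.

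**Theorem 1.3.** *For every $m\geq2$, the space $\mathcal G_m$ is computably homeomorphic to $\mathcal U$. In particular, all these spaces are homeomorphic.*

**Theorem 1.4.** *For every $m\geq 2$, the Cantor–Bendixson rank of $\mathcal G_m$ is $\omega_1^{\mathrm{CK}}$, the least non-computable ordinal. Every computable ordinal is the rank of a 2-generated finitely presented group with decidable word problem.*

In Section 3 we realize $P$ by the submodules of a finitely presented module. In Section 4 we turn submodules into normal subgroups, and remove all other normal subgroups from a suitable clopen set. The theorems are proved in Section 5. In Section 6 we answer questions from [CGP07] and [Rau21], and identify the space of subgroups of $F_2\times F_2$.

## 2. Preliminaries

We write $[x,y]=xyx^{-1}y^{-1}$ and $\Gamma'=[\Gamma,\Gamma]$. The field with two elements is denoted by $\mathbb F$. Algebras are associative and unital, and modules are left modules.

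### 2.1. Effectively closed sets

For a word $u\in\{0,1\}^*$, let $[u]$ be the set of sequences that start with $u$. A subset of $\{0,1\}^{\mathbb N}$ is **effectively closed** if its complement is $\bigcup_{u\in\Sigma}[u]$ for a recursively enumerable set of words $\Sigma$. The set $P_e$ is obtained by taking the $e$-th recursively enumerable set as $\Sigma$. We write $P\cong P'$ for computably homeomorphic sets, and $P\sqcup P'=0P\cup1P'$.

We use the following consequence of effective compactness; see [CV25, Section 2.6].

**Proposition 2.1.** *A computable bijection between effectively closed subsets of $\{0,1\}^{\mathbb N}$ has a computable inverse.*

Let $X$ be a compact metrizable space. Its **Cantor–Bendixson derivatives** $X^{(\alpha)}$ are obtained by repeatedly removing isolated points, taking intersections at limit ordinals. A point has **rank** $\alpha$ if it lies in $X^{(\alpha)}\setminus X^{(\alpha+1)}$. The **rank** of $X$ is the least $\alpha$ with $X^{(\alpha)}=X^{(\alpha+1)}$. The rank of a point does not change when $X$ is replaced by a clopen neighborhood of that point.

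**Theorem 2.2** ([Kre59]; see also [CCSSW86]). *Every effectively closed set has rank at most $\omega_1^{\mathrm{CK}}$. For every computable ordinal $\alpha$ there is an effectively closed set in which $0^\infty$ has rank $\alpha$.*

The second assertion follows by effective transfinite recursion, starting from $\{0^\infty\}$ and using the operation $(X_n)_{n}\mapsto\{0^\infty\}\cup\bigcup_n0^n1X_n$.

### 2.2. Spaces of normal subgroups

A computable numbering of $F_m$ identifies $\mathcal G_m$ with an effectively closed subset of $\{0,1\}^{\mathbb N}$. For a finitely generated group $\Gamma$, let $\mathcal N(\Gamma)$ be its space of normal subgroups. An epimorphism $F_m\to\Gamma$ identifies $\mathcal N(\Gamma)$ with a closed subset of $\mathcal G_m$. This subset is effectively closed if $\Gamma$ is recursively presented, and clopen if $\Gamma$ is finitely presented. Different epimorphisms give computably homeomorphic sets. For $c\in\Gamma$ we consider the clopen set
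$$\mathcal N(\Gamma;c)=\{N\in\mathcal N(\Gamma):c\notin N\}.$$

A sequence in a finitely generated group or module is **computable** if it is given by a computable sequence of expressions in the generators. If $(a_i)$ is a computable sequence in $\Gamma$, then $N\mapsto\{i:a_i\in N\}$ is a computable map from $\mathcal N(\Gamma)$ to $\{0,1\}^{\mathbb N}$.

The following double commutator argument is classical.

**Lemma 2.3.** *Let $N\trianglelefteq\Gamma$, let $g\in N$, and let $L\leq\Gamma$ be a subgroup that commutes with $gLg^{-1}$. Then $L'\subset N$.*

*Proof.* For $u,v\in L$ we have $[u,g]=u\cdot gu^{-1}g^{-1}\in N$. The second factor commutes with $v$, so $[u,v]=[[u,g],v]\in N$. ∎

### 2.3. Three results on finite presentability

The first result is the linear version of the Rips construction [Rip82].

**Theorem 2.4** (Haglund and Wise [HW08]). *For every finitely presented group $H$ there are $d\geq1$, a finitely presented subgroup $G\leq\mathrm{SL}_d(\mathbb Z)$, and an epimorphism $G\to H$ with finitely generated kernel.*

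Let $\mathbb Z_2$ be the ring of 2-adic integers. A **ball** of $\mathbb Z_2^d$ is a set $a+2^j\mathbb Z_2^d$ with $a\in\mathbb Z^d$ and $j\geq0$. Let $W_d$ be the group of homeomorphisms of $\mathbb Z_2^d$ that, on each piece of some finite partition into balls, have the form
$$x\mapsto2^kx+v,\qquad k\in\mathbb Z,\quad v\in\mathbb Z[1/2]^d.$$
This is the Röver–Nekrashevych group of the self-similar action of $\mathbb Z^d$ by translations on the tree of balls. The Röver–Nekrashevych group of a finitely presented self-similar group is finitely presented [Sco84]; see also [SWZ19]. In particular:

**Theorem 2.5** (Scott). *The group $W_d$ is finitely presented.*

**Theorem 2.6** (Bridson, Howie, Miller and Short [BHMS13, Theorem A]). *Let $\Gamma_1,\dots,\Gamma_n$ be finitely presented groups, $n\geq 2$. A subgroup of $\Gamma_1\times\dots\times\Gamma_n$ that projects onto $\Gamma_i\times\Gamma_j$ for all $i\neq j$ is finitely presented.*

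## 3. From effectively closed sets to modules

In this section we realize an effectively closed set as a space of submodules. Submodules are stable under intersection, so we first need a description of $P$ with the same feature. The lexicographic order provides one.

### 3.1. Sequences as cuts

Given $r\colon\mathbb N^2\to\mathbb N$, we say that $C\subset\mathbb N$ is **$r$-closed** if $r(i,t)\in C$ for all $i\in C$ and $t\in\mathbb N$. We set
$$\mathcal C(r)=\{C\subset\mathbb N: C\text{ is $r$-closed},\ 0\in C,\ 1\notin C\}.$$
This set is effectively closed when $r$ is computable.

**Lemma 3.1.** *For every effectively closed set $P$ there are a primitive recursive function $r$ and a computable homeomorphism $P\to\mathcal C(r)$ that carries the lexicographic order to inclusion.*

*Proof.* Let $\mathcal D$ consist of the eventually zero sequences, ordered lexicographically, together with a new greatest element $\top$. For $x\in\{0,1\}^{\mathbb N}$ put
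$$\operatorname{cut}(x)=\{\delta\in\mathcal D:\delta\leq x\}.$$
This map is computable and order preserving. It is injective, because $x<y$ implies $x<\delta\leq y$ for some $\delta\in\mathcal D$.

Its image consists of all initial segments $C$ of $\mathcal D$ with $0^\infty\in C$ and $\top\notin C$. Indeed, given such a $C$, let $x$ be its supremum in $\{0,1\}^{\mathbb N}$, so that $C\subset\operatorname{cut}(x)$. If $\delta=u10^\infty$ is not in $C$, then all elements of $C$ are at most $u01^\infty$. Hence $x<\delta$, which proves $C=\operatorname{cut}(x)$.

For a word $u$, let $u^-=u0^\infty$, and let $u^+$ be the least element of $\mathcal D$ greater than $u1^\infty$. Then $x\in[u]$ if and only if $u^-\in\operatorname{cut}(x)$ and $u^+\notin\operatorname{cut}(x)$.

Write the complement of $P$ as $\bigcup_{u\in\Sigma}[u]$, with $\Sigma$ recursively enumerable. Declare $\delta\to\delta'$ if $\delta'\leq\delta$, or if $(\delta,\delta')=(u^-,u^+)$ for some $u\in\Sigma$. The cuts of elements of $P$ are exactly the sets that are closed under $\to$, contain $0^\infty$, and omit $\top$.

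Finally, identify $\mathcal D$ computably with $\mathbb N$, sending $0^\infty$ to $0$ and $\top$ to $1$. If $t$ codes the pair $(j,s)$, let $r(i,t)=j$ when $i\to j$ is enumerated within $s$ steps, and let $r(i,t)=i$ otherwise. This function is primitive recursive, and a set is $r$-closed exactly when it is closed under $\to$. Proposition 2.1 finishes the proof. ∎

### 3.2. A finitely presented module

We compute with **loop programs** on registers $x_1,\dots,x_k$. These are built from the instructions $x_j:=x_j+1$ and $x_j:=0$ by two operations. One is concatenation. The other forms the loop "repeat $q$ exactly $x_j$ times" from a program $q$ that does not mention $x_j$. Each program $p$ defines a total function $p\colon\mathbb N^k\to\mathbb N^k$.

Every primitive recursive function is computed by a loop program with enough auxiliary registers [MR67]. A program can start by setting these registers to zero, so their initial contents are irrelevant.

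The module below has two layers. The first is used to define operators by finitely many relations, and the second inherits only some of these operators. Passing from a free copy to a restricted one in this way is reminiscent of Higman's rope trick [Hig61].

**Proposition 3.2.** *Let $r$ be primitive recursive. There are a finitely presented $\mathbb F$-algebra $\Lambda$, a cyclic finitely presented $\Lambda$-module $M$, and a computable sequence $(v_i)$ in $M$ with the following property. The map $N\mapsto\{i:v_i\in N\}$ is a bijection from the set of submodules that omit $v_1$ onto $\mathcal C(r)$.*

*Proof.* Choose $k\geq2$ and programs $\kappa,\rho$ such that, for all $x\in\mathbb N^k$,
$$\kappa(x)=(x_1,x_1,x_3,\dots,x_k),\qquad \rho(x)_1=r(x_1,x_2).$$

**The operators.** Let $U$ be the $\mathbb F$-vector space with basis $(e_x)_{x\in\mathbb N^k}$, and let $\epsilon_j$ be the $j$-th unit vector of $\mathbb N^k$. Let $\mathcal B$ be the following finite family of operators on $U$:

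- $S_je_x=e_{x+\epsilon_j}$ and $Z_je_x=e_{x-x_j\epsilon_j}$, for $1\leq j\leq k$.
- $D_je_x=e_{x-\epsilon_j}$ if $x_j>0$, and $D_je_x=0$ otherwise, for $1\leq j\leq k$.
- $T_pe_x=e_{p(x)}$, for each program $p$ occurring in the construction of $\kappa$ or $\rho$. For a single instruction, $T_p$ is one of the $S_j$ or $Z_j$.

Let $\mathcal L\subset\mathcal B$ consist of $T_\kappa$, $T_\rho$, and the operators $S_j,D_j$ with $j\geq2$. On $M_0=U\oplus U$ define
$$B(u,u')=(Bu,u')\quad(B\in\mathcal B),\qquad \bar R(u,u')=(u,Ru')\quad(R\in\mathcal L),\qquad\iota(u,u')=(0,u).$$

**The presentation.** Let $\Lambda$ be the algebra generated by the symbols $B$, $\bar R$ and $\iota$, subject to the following finitely many relations.

1. $S_iS_j=S_jS_i$, $D_iS_j=S_jD_i$ and $Z_iS_j=S_jZ_i$ for $i\neq j$. Also $D_jS_j=1$ and $Z_jS_j=Z_j$.
2. $T_p=T_{q'}T_q$ when $p$ is $q$ followed by $q'$.
3. $T_pZ_j=Z_j$ and $T_pS_j=S_jT_qT_p$ when $p$ is the loop that repeats $q$ exactly $x_j$ times.
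4. $\iota^2=0$, $B\iota=\iota$, $\bar R\iota=\iota R$ and $\bar RS_j=S_j\bar R$.

All of them hold in $M_0$. For (3), note that $q$ commutes with incrementing $x_j$, and so $p(x+\epsilon_j)=q(p(x))+\epsilon_j$.

We claim that $M_0$ is presented by the generator $e=(e_0,0)$ and the relations
$$D_je=0,\qquad Z_je=e,\qquad\bar Re=e.$$
Let $\widetilde M$ be the module with this presentation. In it, put $\tilde e_x=S_1^{x_1}\cdots S_k^{x_k}e$ and $\tilde f_x=\iota\tilde e_x$. By (1), the generators $S_j,D_j,Z_j$ act on the vectors $\tilde e_x$ by the same formulas as on $U$.

We show that $T_p\tilde e_x=\tilde e_{p(x)}$ by induction on the construction of $p$. For concatenations this follows from (2). For a loop we use (3) and a second induction on $x_j$. If $x_j=0$, then $T_p\tilde e_x=T_pZ_j\tilde e_x=\tilde e_x$. The inductive step is
$$T_p\tilde e_{x+\epsilon_j}=S_jT_qT_p\tilde e_x=\tilde e_{q(p(x))+\epsilon_j}=\tilde e_{p(x+\epsilon_j)}.$$
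Finally, (4) gives
$$\bar R\tilde e_x=\tilde e_x,\qquad \bar R\tilde f_x=\iota R\tilde e_x,\qquad B\tilde f_x=\tilde f_x,\qquad\iota\tilde f_x=0.$$
Thus the vectors $\tilde e_x,\tilde f_x$ span a submodule containing $e$, which must be $\widetilde M$. The natural map $\widetilde M\to M_0$ sends this spanning family to a basis, so it is an isomorphism.

**The submodules.** For $t\geq0$ put $\Pi_{j,t}=(1-S_jD_j)D_j^t$. On $U$, this operator sends $e_x$ to $e_{x-t\epsilon_j}$ if $x_j=t$, and to $0$ otherwise. On $M_0$ it annihilates $0\oplus U$.

Let $N$ be a submodule of $M_0$. Suppose that $(u,u')\in N$ and that $e_x$ occurs in $u$. Then
$$e=\Pi_{1,x_1}\cdots\Pi_{k,x_k}(u,u')\in N,$$
so $N=M_0$. Hence the proper submodules are exactly the sets $0\oplus U'$, where $U'\subset U$ is an $\mathcal L$-invariant subspace.

Let $U'$ be such a subspace, and suppose that $e_x$ occurs in $u\in U'$. The vector $\Pi_{2,x_2}\cdots\Pi_{k,x_k}u$ is a sum of distinct vectors $e_{i\epsilon_1}$, one of which is $e_{x_1\epsilon_1}$. Applying $T_\kappa$ and then $\Pi_{2,x_1}$ isolates this term. Therefore $e_{x_1\epsilon_1}\in U'$. Using $S_2,\dots,S_k$, we get $e_y\in U'$ whenever $y_1=x_1$. It follows that
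$$U'=\operatorname{span}\{e_x:x_1\in C\}$$
for some $C\subset\mathbb N$. A subspace of this form is $\mathcal L$-invariant exactly when it is $T_\rho$-invariant, that is, when $C$ is $r$-closed.

Put $v_i=\iota S_1^ie$. We have shown that $N\mapsto\{i:v_i\in N\}$ is a bijection from the proper submodules of $M_0$ onto the $r$-closed sets. A submodule that omits $v_1$ is proper. Thus $M=M_0/\Lambda v_0$, with the images of the $v_i$, has the required property. ∎

## 4. From modules to groups

In this section we pass from modules to 2-generated groups in three steps. Each step preserves both finite presentability and the relevant set of subobjects.

### 4.1. A finitely presented semidirect product

An abelian group of infinite rank needs infinitely many commutation relations. As in Baumslag's example [Bau72], we derive them from finitely many by adding an automorphism.

**Proposition 4.1.** *Let $M$ be a cyclic finitely presented module over a finitely presented $\mathbb F$-algebra $\Lambda$, and let $A=M^4$. There is a finitely presented group $H$ acting on $A$ such that:*

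1. *$A\rtimes H$ is finitely presented.*
2. *The $H$-invariant subgroups of $A$ are exactly the sets $N^4$, where $N$ is a submodule of $M$.*
3. *Some $\theta\in H'$ satisfies $1+\theta+\theta^2=0$ on $A$.*

*Moreover, if $(v_i)$ is computable in $M$, then $((v_i,0,0,0))_i$ is computable in $A\rtimes H$.*

*Proof.* The matrix algebra $\operatorname{Mat}_2(\Lambda)$ is finitely presented. The column module $V=M^2$ is cyclic and finitely presented over it, and its submodules are the sets $N^2$. This algebra is generated by finitely many units, namely
$$\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&\lambda\\0&1\end{pmatrix}\quad(\lambda\text{ a generator of }\Lambda).$$
Hence it is a quotient of $\mathbb F[\Phi]$ for a finitely generated free group $\Phi$, and the kernel is a finitely generated two-sided ideal. We can therefore write
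$$V=\mathbb F[\Phi]\big/\big(\mathbb F[\Phi]\,\mathcal R\,\mathbb F[\Phi]+\mathbb F[\Phi]\,\mathcal Q\big),$$
where $\mathcal R,\mathcal Q\subset\mathbb F[\Phi]$ are finite and $\mathcal R$ annihilates $V$.

Let $H$ be generated by $\Phi\times\Phi$ and two new letters $\sigma,\tau$. We impose the relations
$$\sigma(f,g)\sigma^{-1}=(g,f),\qquad[\tau,(f,f)]=1\qquad(f,g\in\Phi),$$
which follow from finitely many of their instances. For each $w=f_1+\dots+f_s\in\mathcal R$ we also impose $\tau_w=1$, where
$$\tau_w=\prod_{l=1}^s(1,f_l)\,\tau\,(1,f_l)^{-1}.$$
The group $H$ acts on $A=V\oplus V$ by
$$(f,g)(u,v)=(fu,gv),\qquad\sigma(u,v)=(v,u),\qquad\tau(u,v)=(u,u+v).$$
This is well defined because $\tau_w$ acts by $(u,v)\mapsto(u,v+wu)$.

The elements $\sigma,\tau$ act as generators of $\mathrm{GL}_2(\mathbb F)$, which spans $\operatorname{Mat}_2(\mathbb F)$. So the invariant subgroups are the sets $V_0\oplus V_0$ with $V_0$ a submodule of $V$, which proves (2). The element $\theta=[\sigma,\tau]$ acts as a matrix of order three in $\mathrm{GL}_2(\mathbb F)$, which proves (3).

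For (1), let $E$ be obtained from $H$ by adding generators $a,b$ and the following relations:

- $a^2=1$ and $[a,b]=1$.
- $a$ commutes with $1\times\Phi$, and $b$ commutes with $\Phi\times1$.
- $\sigma a\sigma^{-1}=b$, $\sigma b\sigma^{-1}=a$, $\tau a\tau^{-1}=ab$ and $\tau b\tau^{-1}=b$.
- $\prod_l(f_l,1)a(f_l,1)^{-1}=1$ for each $f_1+\dots+f_s\in\mathcal Q$.

The group $E$ is finitely presented. It maps onto $A\rtimes H$, with $a$ and $b$ going to the generators of the two copies of $V$.

In $E$, the conjugate $a_f=(f,g)a(f,g)^{-1}$ does not depend on $g$, and $b_g=(f,g)b(f,g)^{-1}$ does not depend on $f$. Conjugating $[a,b]=1$ by $(f,g)$ gives $[a_f,b_g]=1$. Since $\tau$ commutes with the diagonal of $\Phi\times\Phi$, we have
$$\tau a_f\tau^{-1}=a_fb_f,\qquad\tau b_g\tau^{-1}=b_g.$$
So $a_fb_f$ commutes with $b_g$, and therefore $b_f$ commutes with $b_g$. Conjugation by $\sigma$ exchanges $a_f$ and $b_f$, so the $a_f$ also commute with each other.

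It follows that the $a_f$ and $b_g$ generate an elementary abelian 2-subgroup $\widetilde A$. The formulas above show that it is normal in $E$, and $E/\widetilde A=H$.

Extend the notation $a_u,b_u$ linearly to $u\in\mathbb F[\Phi]$. For $w\in\mathcal R$ we have
$$a_u=\tau_wa_u\tau_w^{-1}=a_ub_{wu},$$
so $b_{wu}=1$. We also have $a_w=1$ for $w\in\mathcal Q$. Conjugating these identities by $\Phi\times\Phi$ and by $\sigma$, we see that $(u,v)\mapsto a_ub_v$ induces a surjection $A\to\widetilde A$. Its composition with $\widetilde A\to A$ is the identity. Hence $E=A\rtimes H$.

For the last assertion, write $v_i=\lambda_ie$, where $e$ generates $M$ and $(\lambda_i)$ is a computable sequence of polynomials in the generators of $\Lambda$. Take $(e,0)$ as the generator of $V$. By substitution we compute elements $u_i\in\mathbb F[\Phi]$ that map to $\operatorname{diag}(\lambda_i,0)$. Then $(v_i,0,0,0)=a_{u_i}$. ∎

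### 4.2. Removing the other normal subgroups

We have no control over the normal subgroups of $H$. We therefore replace $H$ by an extension in which all nontrivial normal subgroups share a nontrivial element.

**Proposition 4.2.** *Let $A$ and $H$ be as in Proposition 4.1. There are a finitely presented group $Q$ and an epimorphism $Q\to H$ such that $\Gamma=A\rtimes Q$ is finitely presented. Moreover, there is $c\in\Gamma'$ such that:*

1. *$\mathcal N(\Gamma;c)$ is the set of $H$-invariant subgroups of $A$.*
2. *Every $N\in\mathcal N(\Gamma;c)$ is contained in $\Gamma'$, and $\Gamma'/N$ has trivial centralizer in $\Gamma/N$.*

*Proof.* Take $G\leq\mathrm{SL}_d(\mathbb Z)$ and $G\to H$ as in Theorem 2.4, and let $W=W_d$. The linear action of $G$ on $\mathbb Z_2^d$ is faithful, permutes the balls, and normalizes $W$. An element of $G\cap W$ agrees with a map $x\mapsto2^kx+v$ on some ball. It is then the scalar $2^k$, and its determinant forces $k=0$.

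Thus $Q=W\rtimes G$ acts faithfully on $\mathbb Z_2^d$. It is finitely presented by Theorem 2.5. The kernel $K$ of the composition $Q\to G\to H$ is finitely generated and contains $W$. We let $Q$ act on $A$ through $H$.

**Finite presentation.** Write $A\rtimes H$ as the quotient of $H*F(a,b)$ by finitely many relators. Each of them is a product of $H$-conjugates of $a^{\pm1}$ and $b^{\pm1}$. Lift the conjugating elements to $Q$. Let $\widetilde\Gamma$ be the quotient of $Q*F(a,b)$ by the lifted relators, and by the relations stating that $a$ and $b$ commute with a finite generating set of $K$.

The subgroup $K$ is normal in $\widetilde\Gamma$, and $\widetilde\Gamma/K=A\rtimes H$. If $\widetilde A$ is the normal closure of $a$ and $b$, then $\widetilde\Gamma=\widetilde A\rtimes Q$. In particular $\widetilde A\cap K=1$, so the quotient by $K$ maps $\widetilde A$ isomorphically onto $A$. Therefore $\widetilde\Gamma=\Gamma$.

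**Normal subgroups.** The group $\Gamma$ acts on $\mathbb Z_2^d$ through $Q$, with kernel $A$. The subgroup $W$ is normal in $\Gamma$, because it is normal in $Q$ and commutes with $A$.

For a ball $B$, let $W_B$ be the subgroup of elements of $W$ supported in $B$. It contains a copy of every finite symmetric group, so $W_B'$ is nonabelian. Fix disjoint balls $B_0,B_1$ and a nontrivial element $c\in W_{B_0}'$.

We claim that every normal subgroup $N\not\subset A$ contains $W_{B_0}'$. Take $g\in N\setminus A$. There is a ball $B$ with $gB\cap B=\emptyset$, and Lemma 2.3 gives $W_B'\subset N$. After shrinking $B$, we may assume that it is disjoint from $B_0$ or from $B_1$. Any two disjoint balls are exchanged by an element of $W$. So $W_B$ is conjugate to $W_{B_0}$, and the claim follows. Since $c\notin A$, this proves (1).

For (2), lift $\theta$ to an element of $Q'$. The map $\theta-1=\theta^2$ is bijective on each $H$-invariant subgroup $N\leq A$. Hence $N=[\theta,N]\subset\Gamma'$.

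Now let $Y=\{g\in\Gamma:[g,\Gamma']\subset N\}$, which is a normal subgroup. Suppose that $Y\not\subset A$. By the claim, $W_{B_0}'\subset Y\cap\Gamma'$. Then the commutator subgroup of $W_{B_0}'$ lies in $N\cap W=1$, a contradiction. So $Y\subset A$, and $Y=[\theta,Y]\subset N$. ∎

### 4.3. Reduction to two generators

The last step uses the wreath product embedding of Neumann and Neumann [NN59]. For $g\in\Gamma$, let $\hat g$ be the element of $\Gamma^{\mathbb Z/n\mathbb Z}$ that equals $g$ at $0$ and is trivial elsewhere.

**Proposition 4.3.** *Let $\Gamma$ be finitely presented, and let $c\in\Gamma'$ satisfy condition (2) of Proposition 4.2. For some $n$ there is a 2-generated finitely presented subgroup $\Delta\leq\Gamma\wr\mathbb Z/n\mathbb Z$ that contains $(\Gamma')^n$, and such that $N\mapsto N^n$ is a bijection $\mathcal N(\Gamma;c)\to\mathcal N(\Delta;\hat c)$.*

*Proof.* Let $g_1,\dots,g_s$ be a list of generators of $\Gamma$ in which each generator appears twice, and let $n=2^{s+1}$. The differences $2^i-2^j$, for $i\neq j$ in $\{1,\dots,s\}$, are nonzero and pairwise distinct modulo $n$. Let $y\in\Gamma^n$ take the value $g_i$ at $2^i$ and be trivial elsewhere. Put $\Delta=\langle y,t\rangle$, where $t$ generates $\mathbb Z/n\mathbb Z$.

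The subgroup $\Delta_0=\Delta\cap\Gamma^n$ has finite index in $\Delta$. It contains the translates $y_i$ defined by $y_i(q)=y(q+2^i)$. We have $y_i(0)=g_i$, and for each $q\neq0$ at most one $y_i$ is nontrivial at $q$. This has three consequences.

- The group $\Delta_0$ projects onto the coordinate $0$, and so onto every coordinate.
- For $i\neq j$, the commutator $[y_i,y_j]$ equals $[g_i,g_j]$ at $0$ and is trivial elsewhere. Taking conjugates, we get $(\Gamma')^n\subset\Delta$.
- The projection of $\Delta_0$ to the coordinates $(0,q)$ contains $\Gamma\times1$, because each generator is listed twice. Hence $\Delta_0$ projects onto every pair of coordinates.

By Theorem 2.6, $\Delta_0$ is finitely presented, and so is $\Delta$.

If $N\in\mathcal N(\Gamma;c)$, then $N\subset\Gamma'$, so $N^n\in\mathcal N(\Delta;\hat c)$. Conversely, take $L\in\mathcal N(\Delta;\hat c)$ and put
$$N=\{g\in\Gamma':\hat g\in L\}.$$
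Then $N\in\mathcal N(\Gamma;c)$ and $N^n\subset L$. The group $\Gamma'/N$ is nontrivial and has trivial centralizer, so it is nonabelian.

An element of $L\setminus\Gamma^n$ would conjugate the copy of $\Gamma'$ at coordinate $0$ to another coordinate. By Lemma 2.3, $\Gamma'/N$ would be abelian. Hence $L\subset\Gamma^n$.

For $z\in L$ and $g\in\Gamma'$, the relation $[z,\hat g]\in L$ gives $[z(0),g]\in N$. By the centralizer condition, $z(0)\in N$. Conjugating by powers of $t$ gives $z\in N^n$. Therefore $L=N^n$. ∎

## 5. Proof of the main results

*Proof of Theorem 1.2.* Apply Lemma 3.1 and then Propositions 3.2, 4.1, 4.2 and 4.3. We obtain $r$, $M$, $(v_i)$, $\Gamma$, $c$ and $\Delta$.

Let $a_i=(v_i,0,0,0)\in A$. This sequence is computable in $\Gamma$, by Proposition 4.1 and a choice of lifts in $Q$ for the generators of $H$. Since $A\subset\Gamma'$, the elements $\hat a_i$ lie in $\Delta$. The group $\Gamma\wr\mathbb Z/n\mathbb Z$ is finitely presented, so an exhaustive search finds a word in $y,t$ that represents $\hat a_i$. Thus $(\hat a_i)$ is computable in $\Delta$.

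The propositions of Section 4 show that $N\mapsto(N^4)^n$ is a bijection from the submodules of $M$ onto $\mathcal N(\Delta;\hat c)$. Moreover, $v_i\in N$ if and only if $\hat a_i\in(N^4)^n$. Put $c_1=\hat c$ and $c_2=\hat a_1$. By Proposition 3.2, the map
$$\{L\trianglelefteq\Delta:c_1,c_2\notin L\}\longrightarrow\mathcal C(r),\qquad L\longmapsto\{i:\hat a_i\in L\}$$
is a bijection. It is computable, so it is a computable homeomorphism by Proposition 2.1. Finally, $\mathcal C(r)\cong P$ by Lemma 3.1.

Since $P$ is nonempty, the domain of this map is nonempty, and so it contains the trivial subgroup. The map preserves inclusions. Hence the trivial subgroup corresponds to the least element of $P$. ∎

We never had to solve the word problem of $\Delta$ or of its quotients. Effective compactness supplies these algorithms, relative to the corresponding point of $P$.

The passage from Theorem 1.2 to Theorem 1.3 rests on an absorption property of $\mathcal U$.

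**Lemma 5.1.** *Let $X$ be an effectively closed set with a clopen subset computably homeomorphic to $\mathcal U$. Then $X\cong\mathcal U$.*

*Proof.* We have $X\cong P\sqcup\mathcal U$, where $P$ is the complement in $X$ of the clopen subset. The set $P$ is effectively closed. By the padding lemma, there is a computable sequence $e_0<e_1<\cdots$ with $P_{e_i}=P$ for all $i$.

Define a map $P\sqcup\mathcal U\to\mathcal U$ as follows. Send $x\in P$ to $0^{e_0}1x$. Send the point $0^{e_i}1x\in\mathcal U$ to $0^{e_{i+1}}1x$, and fix all other points of $\mathcal U$. This is a bijection. It is computable, because it never shortens the initial block of zeros of a point of $\mathcal U$, and the set $\{e_i\}$ is decidable. Proposition 2.1 concludes the proof. ∎

*Proof of Theorem 1.3.* The set $\mathcal U$ is effectively closed. Applying Theorem 1.2 to it, we obtain a finitely presented quotient $\Delta$ of $F_m$ such that $\mathcal N(\Delta)$ has a clopen subset computably homeomorphic to $\mathcal U$. As $\mathcal N(\Delta)$ is clopen in $\mathcal G_m$, Lemma 5.1 applies. ∎

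*Proof of Theorem 1.4.* The rank of $\mathcal G_m$ is at most $\omega_1^{\mathrm{CK}}$ by Theorem 2.2. Given a computable ordinal $\alpha$, choose an effectively closed set $P$ in which $0^\infty$ has rank $\alpha$, and apply Theorem 1.2. The marked group $\Delta$ corresponds to $0^\infty$, so it has rank $\alpha$ in $\mathcal G_m$. It is the image of a computable point under a computable map, so its word problem is decidable. ∎

## 6. Applications

Cornulier, Guyot and Pitsch [CGP07] asked whether every finitely generated group with decidable word problem is a limit of isolated groups. The answer is negative, even for finitely presented groups.

**Corollary 6.1.** *There is a finitely presented group with decidable word problem that, for every marking, has a neighborhood without isolated points.*

*Proof.* Apply Theorem 1.2 to $P=\{0,1\}^{\mathbb N}$. The group $\Delta$ corresponds to the computable point $0^\infty$. The trivial subgroup has a clopen neighborhood in $\mathcal N(\Delta)$ that is a Cantor set, and every marking identifies $\mathcal N(\Delta)$ with a clopen subset of some $\mathcal G_m$. ∎

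Rauzy [Rau21] raised the continuity problem for marked groups. It asks whether a property that can be decided from a program for the word problem must be clopen among the groups with decidable word problem. The answer is also negative. The set $P$ used below follows an idea of Friedberg [Fri58].

**Corollary 6.2.** *There is a finitely presented marked group $\Delta\in\mathcal G_2$ with decidable word problem such that:*

1. *$\Delta$ is a limit of other marked groups with decidable word problem.*
2. *There is an algorithm that, given a program solving the word problem of a group in $\mathcal G_2$, decides whether this marked group equals $\Delta$.*

*Proof.* Let $(\varphi_e)$ be the standard numbering of the partial computable functions. Let $P$ be the set of sequences $x$ with the following property: if $x$ starts with $0^n1$, then $x(n+1+e)\neq\varphi_e(n+1+e)$ for every $e\leq n$ for which the right side is defined. This set is effectively closed and contains $0^\infty$. For each $n$ it contains an eventually zero sequence starting with $0^n1$. So $0^\infty$ is a limit of other computable points of $P$.

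If $\varphi_e$ is a point of $P$ that starts with $0^n1$, then $e>n$. Hence a point $\varphi_e$ of $P$ equals $0^\infty$ exactly when $\varphi_e(0)=\dots=\varphi_e(e)=0$.

Apply Theorem 1.2 to $P$. Then (1) is immediate. For (2), first use finitely many queries to test whether the input lies in the clopen set given by the theorem, and answer negatively if it does not. Otherwise compute an index $e$ for its image in $P$, and inspect the first $e+1$ digits. ∎

Lemma 5.1 also identifies other spaces of subgroups.

**Corollary 6.3.** *The following spaces are computably homeomorphic to $\mathcal U$, and so have Cantor–Bendixson rank $\omega_1^{\mathrm{CK}}$:*

1. *The space $\mathcal N(\Gamma)$, for every finitely generated and recursively presented group $\Gamma$ that surjects onto $F_2$.*
2. *The space of all subgroups of $F_2\times F_2$.*

*Proof.* These spaces are effectively closed, so it suffices to find a clopen copy of $\mathcal G_2$ in each. In (1), the kernel of $\Gamma\to F_2$ is finitely normally generated, and we take the normal subgroups containing it. In (2), we take the subgroups containing the diagonal, which is finitely generated. They are exactly the groups $\{(x,y):x^{-1}y\in N\}$ with $N\trianglelefteq F_2$, and this correspondence is computable in both directions. ∎

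## 7. Further remarks and questions

Theorem 1.2 shows that the Medvedev degrees of nonempty clopen subsets of $\mathcal G_m$ are exactly the $\Pi^0_1$ degrees. This parallels the classification problem for subshifts of finite type in [CV25, Chapter 5]. Universality phenomena like the one in Theorem 1.3 appear in Hanf's work on the Boolean algebra of first-order logic [Han75].

The group $Q$ in Proposition 4.2 is isolated. Thus every finitely presented group is the quotient of an isolated group by a finitely generated normal subgroup. Without the condition on the kernel, this was proved in [CGP07].

The groups constructed here contain $W_d$, so they are neither amenable nor residually finite. The examples of [Cor11] are virtually metabelian, which suggests the following question.

**Question 7.1.** Which ordinals are the Cantor–Bendixson rank of a finitely presented solvable group?

For $d\geq2$, the space of $\mathbb Z^d$-subshifts has infinite Cantor–Bendixson rank [GN24]. By Lemma 5.1, the next question reduces to finding one subshift of finite type whose space of subsystems has a clopen copy of $\mathcal U$.

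**Question 7.2.** Is the space of subshifts of $\{0,1\}^{\mathbb Z^2}$ computably homeomorphic to $\mathcal U$?
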